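\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\b}{\beta}
\renewcommand{\a}{\alpha}
\renewcommand{\d}{\delta}
\renewcommand{\l}{\lambda}
\renewcommand{\L}{\Lambda}
\renewcommand{\P}{\mathbb P}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
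\newcommand{\sP}{\mathsf P}
\newcommand{\sW}{\mathsf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\diam}{\operatorname{diam}}

\title[The SOS surface above a wall at all temperatures]{The probability that the $(2+1)$-dimensional SOS surface stays above a wall: surface-order asymptotics at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every inverse temperature $\b>0$ we determine, up to an error $o(L)$, the logarithm of the probability that the SOS surface with zero boundary condition is nonnegative in a square of side $2L+1$. The leading term $-2\tau_\b(0)L\log L$, found by Caputo, Martinelli and Toninelli for large $\b$, persists throughout the localized phase. There the coefficient of $L$ is the sum of a positive boundary constant and an explicit nonconstant periodic function of $\log L$. In infinite volume only the periodic function is present. In the rough phase the probability is $\exp(-\kappa_\b L+o(L))$ with $\kappa_\b>0$. In place of cluster expansions we use an exchange inequality for level lines that holds at all temperatures.
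\end{abstract}
\maketitle

\section{Introduction}

For a finite set $V\subset\Z^2$, the SOS measure at inverse temperature $\b>0$ with zero boundary condition is
\[
\P_V(\eta)=\frac1{Z_V}\exp\Big(-\b\sum_{xy}|\eta(x)-\eta(y)|\Big),
\]
where $\eta:\Z^2\to\Z$ vanishes outside $V$ and the sum is over nearest neighbor bonds. Let $\L_L=[-L,L]^2\cap\Z^2$. There is a roughening point $\b_R\in(0,\infty)$ such that the variance of $\eta(0)$ under $\P_{\L_L}$ stays bounded as $L\to\infty$ if and only if $\b>\b_R$; see \cite{BW,FS,AHPS,vEL,Lam}. In that case $\P_{\L_L}$ converges to an infinite volume measure $\P$.

We study the probability that the surface is nonnegative in all of $\L_L$. It is governed by the following quantity.

\begin{definition}\label{def:tau}
Let $Z^\xi_{\L_L}$ be the partition function with boundary condition $\xi(x_1,x_2)=\one\{x_2\ge0\}$. The step free energy is
\[
\tau_\b(0)=-\lim_{L\to\infty}\frac1{2\b L}\log\frac{Z^\xi_{\L_L}}{Z_{\L_L}}.
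\]
\end{definition}

The limit exists for all $\b$ (Lemma \ref{lem:tension}), and it is positive exactly when $\b>\b_R$ (Corollary \ref{cor:rough}). Caputo, Martinelli and Toninelli \cite{CMT} proved that, for $\b$ large enough, the logarithm of the probability above is $-2\tau_\b(0)L\log L+o(L\log L)$. We remove the restriction on $\b$ and identify the next term.

\begin{theorem}\label{th:main}
For every $\b>0$ there are a constant $\kappa_\b\in(0,\infty)$ and a continuous function $\Phi_\b$ of period one such that, as $L\to\infty$,
\begin{equation}\label{main1}
\log\P_{\L_L}(\eta\ge0\text{ on }\L_L)=-2\tau_\b(0)L\log L-\Big[\Phi_\b\Big(\frac{\log L}{4\b}\Big)+\kappa_\b\Big]L+o(L).
\end{equation}
If $\b\le\b_R$, then $\tau_\b(0)=0$ and $\Phi_\b=0$. If $\b>\b_R$, then $\tau_\b(0)>0$, $\Phi_\b$ is the nonconstant function \eqref{Phi} below, and
\begin{equation}\label{main2}
\log\P(\eta\ge0\text{ on }\L_L)=-2\tau_\b(0)L\log L-\Phi_\b\Big(\frac{\log L}{4\b}\Big)L+o(L).
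\end{equation}
\end{theorem}

To describe $\Phi_\b$, let $\b>\b_R$. The free energy of a step with displacement $z$ defines a norm $\s(z)$ on $\R^2$, with $\s_0:=\s(e_1)=\b\tau_\b(0)$. Let $\sW=\{x:x\cdot z\le\s(z)\ \forall z\}$ be its Wulff shape and set
\[
\l_\pm=\s_0\pm\tfrac12\sqrt{|\sW|},\qquad c_\b=\lim_{h\to\infty}e^{4\b h}\,\P(\eta(0)=h),\qquad u_0=\frac1{4\b}\log\frac{c_\b}{\l_+}.
\]
We shall see that $0<c_\b<\infty$. With $t$ the fractional part of $u+u_0$,
\begin{equation}\label{Phi}
\Phi_\b(u)=8\s_0(u_0-t)+\frac{4\l_+e^{-4\b(1-t)}-4\l_-e^{-4\b t}}{1-e^{-4\b}}.
\end{equation}

The formula is explained by the low temperature picture of Caputo, Lubetzky, Martinelli, Sly and Toninelli \cite{CLMST}, in which the conditioned surface is a stack of layers. Let $Q=[-1,1]^2$ and suppose that the $h$-th layer occupies the region $LA$. Its boundary costs $L\,\cW(A)$, where $\cW$ is the perimeter in the norm $\s$. At every site that it leaves uncovered, downward spikes of depth $h$ are forbidden, at a cost of about $c_\b e^{-4\b h}$ per site. If the layers did not interact, the total cost would be
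\begin{equation}\label{layers}
L\sum_{h\ge1}\varphi(c_\b Le^{-4\b h}),\qquad \varphi(\l)=\inf_A\big\{\cW(A)+\l|Q\setminus A|\big\}.
\end{equation}
Evaluating this sum gives \eqref{main2}. With zero boundary condition the lowest level lines are squeezed against $\partial\L_L$, and this produces $\kappa_\b$.

Two obstacles stand in the way of a proof. There are about $\log L$ layers, so the error per layer has to be controlled quantitatively. Moreover, no convergent expansion is available near $\b_R$. We handle both with an exchange inequality (Theorem \ref{th:exchange}). It says that pieces of level line in disjoint regions can be erased, each at the price of a two-point function of the dual spin model, whatever the surface does elsewhere.

\subsection{Discussion}
Entropic repulsion for discrete surfaces was first established in \cite{BEF}. The result of \cite{CMT} was extended to $|\nabla\eta|^p$ models in \cite{CMT2}, again to leading order and for large $\b$. At low temperature the conditioned surface is now understood in great detail: see \cite{CLMST,CL} for its height and limit shape, and \cite{CHKS} for the fluctuations of its level lines. We know of no earlier result on the term of order $L$, nor of a proof of the leading term outside the perturbative regime. For the two-dimensional Gaussian free field, second order asymptotics of a hard wall probability are studied in \cite{FLW}.

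Several of our tools come from elsewhere. Ginibre's inequality \cite{Gin} was brought to bear on height functions by van Engelenburg and Lis \cite{vEL}, and Lemma \ref{lem:ginibre} follows their method; see also \cite{AHPS}. The cuts of Section \ref{sec:cuts} are a version of the level lines of Lammers \cite{Lam}, and the FKG property of $|\eta|$ is due to Lammers and Ott \cite{LO}. For the height function dual to the XY model, relations between the mass of the spin model, localization and surface tension were proved in \cite{Lam2,DL}, where related multipoint inequalities also appear. Theorem \ref{th:exchange} plays the role that the Simon--Lieb inequality \cite{Lieb} and the random-line inequalities \cite{PV} play for spin systems. The variational problem in \eqref{layers} is that of Schonmann and Shlosman \cite{SS}, used for SOS in \cite{CLMST}. The cutting argument in Lemma \ref{lem:grid} is borrowed from the $L^1$ theory of the Wulff construction \cite{Bod,CP}. For large $\b$, the constant $c_\b$ was introduced in \cite{CLMST}.

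We do not obtain a rate for the error $o(L)$ or a closed formula for $\kappa_\b$. The exact Markov property behind the proof is special to the potential $|\cdot|$.

\section{Duality, cuts and surface tension}

We treat separately the cases $\s_0>0$ and $\s_0=0$, and match them with the two phases in Corollary \ref{cor:rough}. Propositions \ref{pr:size} and \ref{pr:decay} are stated in this section and proved in Section \ref{sec:exchange}, which is independent of Section \ref{sec:lower}.

\subsection{Basic definitions and notation}
Positive constants $c,C$ may depend on $\b$ and change from line to line. Distances are in the sup norm. A bond is identified with the dual bond that crosses it. For $V\subset\Z^2$, let $\cB_V$ be the set of bonds with an endpoint in $V$, let $\partial_eV$ be the set of bonds with exactly one, and let $\partial V$ be the set of sites of $V^c$ adjacent to $V$. Let $\bar V$ be the union of the closed unit squares centered in $V$. A finite set $V$ is \emph{hole-free} if $V^c$ is connected.

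Let $\Omega_V^\xi$ be the set of height functions equal to $\xi$ off $V$. The Gibbs measure on it, with energy $\sum_{xy\in\cB_V}|\eta(x)-\eta(y)|$, is $\P_V^\xi$, and its partition function is $Z_V^\xi$. We omit $\xi$ when it is zero, and we write
\[
F_h=\{\eta\ge-h\text{ on }\L_L\}.
\]
The Gibbs weight satisfies the FKG lattice condition jointly in the interior and boundary heights. Hence the FKG inequality and monotonicity in $\xi$ hold. Since marginals inherit the lattice condition \cite{KR}, we also have
\begin{equation}\label{supermod}
Z_V^{\xi\vee\xi'}Z_V^{\xi\wedge\xi'}\ge Z_V^\xi Z_V^{\xi'}.
\end{equation}
Changing a single height shows that, for $x\in V$,
\begin{equation}\label{energy}
\P_V^\xi(\eta(x)=j)\ge e^{-4\b|j-k|}\,\P_V^\xi(\eta(x)=k).
\end{equation}
All of this remains true above a floor, provided that the height $j$ is allowed.

\subsection{Duality}
A \emph{form} is a finitely supported antisymmetric integer function on oriented bonds. We write $\nabla\eta(x,y)=\eta(y)-\eta(x)$. For a dual path $\g$, let $\a^\g(x,y)$ be the algebraic number of times that $\g$ crosses $xy$ with $y$ on its left. If $\g$ is closed, $\a^\g$ is the gradient of its winding number. Define
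\[
R_V(\a)=\frac1{Z_V}\sum_{\eta\in\Omega_V^0}\exp\Big(-\b\sum_e|\nabla\eta(e)+\a(e)|\Big),
\]
where $e$ runs over all bonds of $\Z^2$. Clearly
\begin{equation}\label{gauge}
R_V(\a+\nabla g)=R_V(\a)\ \text{ if }g\in\Omega_V^0,\qquad R_V(\a+\a')\ge e^{-\b\|\a'\|_1}R_V(\a).
\end{equation}
Also, $R_{\cup V_i}(\sum\a_i)=\prod R_{V_i}(\a_i)$ if the sets $\cB_{V_i}\cup\operatorname{supp}\a_i$ are pairwise disjoint.

Consider a probability density on a torus proportional to $\exp(\sum_mJ_m\cos(m\cdot\theta))$, with integer vectors $m$ and summable $J_m\ge0$. Ginibre's inequality \cite{Gin} states that the functions $\cos(m\cdot\theta)$ are nonnegatively correlated, so that their means increase with every $J_m$. It applies here because
\[
f(\theta):=\sum_{n\in\Z}e^{-\b|n|+in\theta}=\frac{\sinh\b}{\cosh\b-\cos\theta}=(1-e^{-2\b})\exp\Big(2\sum_{k\ge1}\frac{e^{-\b k}}k\cos k\theta\Big).
\]

\begin{lemma}\label{lem:ginibre}
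\begin{enumerate}[(i)]
\item If $V\subset V'$, then $R_V(\a)\le R_{V'}(\a)\le1$ for every form $\a$.
\item If $x\in V\subset\L_L$ and $d=d(x,\L_L^c)$, then for $h\ge0$
\[
\P_V(\eta(x)\ge h)\le2\exp\big(-ch/\sqrt{\log(1+d)}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite set $E\supset\cB_{V'}\cup\operatorname{supp}\a$ of bonds, each with an orientation. For $\theta\in(\R/2\pi\Z)^E$ define $D\theta$ by $\sum_e\theta_e\nabla\eta(e)=\sum_x\eta(x)D\theta(x)$. Let $\langle\cdot\rangle_{V,t}$ have density proportional to $\prod_ef(\theta_e)\prod_{x\in V}e^{t\cos D\theta(x)}$. The Fourier coefficients $I_n(t)$ of $e^{t\cos\theta}$ satisfy $1\ge I_n(t)/I_0(t)\to1$ as $t\to\infty$. Fourier expansion therefore gives
\[
R_V(\a)=\lim_{t\to\infty}\langle\cos(\a\cdot\theta)\rangle_{V,t}.
\]
Enlarging $V$ adds nonnegative couplings, which proves (i).

For $v\in\R^E$ the same expansion gives
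\[
\E_V\cos(v\cdot\nabla\eta)=\lim_{t\to\infty}\Big\langle\prod_e\frac{f(\theta_e+v_e)}{f(\theta_e)}\Big\rangle_{V,t}\ge e^{-C\|v\|_2^2}.
\]
Here we used Jensen's inequality, the symmetry $\theta\mapsto-\theta$ and the boundedness of $(\log f)''$. Scaling $v$ to zero yields $\E_V(v\cdot\nabla\eta)^2\le C\|v\|_2^2$. Take for $v$ the gradient of the Green function of $V$ with pole $x$. Then $v\cdot\nabla\eta=\eta(x)$ and $\|v\|_2^2\le C\log(1+d)$.

The law of $\eta(x)$ is symmetric. It is also log-concave, as in \cite{Sh}: apply the lattice condition to the boundary data ($k+1$ at $x$, $0$ off $V$) and ($k$ at $x$, $1$ off $V$). Thus $h\mapsto\P_V(\eta(x)\ge h)$ is log-concave. It is at least $1/2$ at $h=0$, and at most $1/4$ at some $h\le C\sqrt{\log(1+d)}$ by Chebyshev's inequality. This implies (ii).
\end{proof}

\subsection{Surface tension}
Let $\sD\subset\R^2$ be compact and convex. Put an angle $\theta_a$ on each dual site of $\sD$, with weight $\prod f(\theta_a-\theta_{a'})$ over the dual bonds in $\sD$. Let $G_\sD(a,b)$ be the mean of $\cos(\theta_a-\theta_b)$. It increases with $\sD$. Let $V(\sD)$ be the set of sites whose unit square lies in $\sD$. Expanding $f$ in Fourier series produces integer flows on the dual bonds of $\sD$, and the sourceless ones are the gradients of the elements of $\Omega^0_{V(\sD)}$. Hence, for any dual path $\g$ in $\sD$ from $a$ to $b$,
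\begin{equation}\label{dual}
G_\sD(a,b)=R_{V(\sD)}(\a^\g)\ge e^{-\b|\g|}.
\end{equation}
We also have
\begin{equation}\label{supermult}
G_\sD(a,a')\ge G_\sD(a,b)\,G_\sD(b,a').
\end{equation}
Indeed, fix $\theta_b=0$. Ginibre's inequality bounds the mean of $\cos\theta_a\cos\theta_{a'}$ from below by the right-hand side. The mean of $\sin\theta_a\sin\theta_{a'}$ is nonnegative because, given the absolute values of the angles in $[-\pi,\pi]$, their signs form a ferromagnetic Ising model.

\begin{lemma}\label{lem:tension}
There is a seminorm $\s$ on $\R^2$, invariant under the lattice symmetries, with the following properties.
\begin{enumerate}[(i)]
\item $G_\sD(a,b)\le e^{-\s(b-a)}$ for all $\sD,a,b$.
\item For every $\e>0$ there is $r$ such that $G_\sD(a,b)\ge e^{-\s(b-a)-\e|b-a|-r}$ whenever $\sD$ contains the $r$-neighborhood of the segment $[a,b]$.
\item The limit in Definition \ref{def:tau} exists, $\s_0:=\s(e_1)=\b\tau_\b(0)<\b$, and $\s_0\|z\|_\infty\le\s(z)\le\s_0\|z\|_1$.
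\end{enumerate}
\end{lemma}

\begin{proof}
The function $\psi(z)=-\log\sup_\sD G_\sD(a,a+z)$ is subadditive on $\Z^2$ and $0\le\psi(z)\le\b\|z\|_1$. So $\s(z)=\lim_k\psi(kz)/k$ extends to a seminorm, $\s\le\psi$, and $\psi(z)=\s(z)+o(|z|)$. This gives (i).

For (ii), fix a large $n$. If $|b-a|<n$, use \eqref{dual}. Otherwise divide $[a,b]$ into pieces of length between $n$ and $2n$, round their endpoints to dual sites, and use \eqref{supermult}. Only finitely many increments occur, and for each of them the supremum defining $\psi$ is attained up to a factor $2$ in a bounded set.

The ratio in Definition \ref{def:tau} equals $G_{\bar\L_L}(a,b)$ with $a,b=(\mp(L+\frac12),-\frac12)$. Apply (i), and apply (ii) after moving $a,b$ inwards by a constant. This gives $\s_0=\b\tau_\b(0)$. Taking for $\sD$ a single unit square,
\[
e^{-\s_0}\ge\frac{\sum_ke^{-\b|k+1|-3\b|k|}}{\sum_ke^{-4\b|k|}}>e^{-\b}.
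\]
The last two bounds in (iii) follow from convexity and symmetry.
\end{proof}

Along the axes we need a rate of convergence.

\begin{proposition}\label{pr:size}
Let $\b>0$ and $n\ge2$. If $[a,b]$ is horizontal or vertical and $\sD$ contains its $2n$-neighborhood, then
\[
G_\sD(a,b)\ge\exp\big(-(\s_0+Cn^{-1}\log n)|b-a|-Cn\big).
\]
\end{proposition}

Suppose that a closed dual path $\g$ consists of paths from $a_i$ to $b_i$ inside pairwise disjoint compact convex sets $\sD_i$, together with $m$ further bonds. By \eqref{gauge}, Lemma \ref{lem:ginibre}(i) and factorization,
\begin{equation}\label{loop}
R_V(\a^\g)\ge e^{-\b m}\prod_iG_{\sD_i}(a_i,b_i)\qquad\text{if }V\supset\textstyle\bigcup_iV(\sD_i).
\end{equation}
Apply this to the four sides of $\bar\L_M$, each shortened by $5n$ at both ends. For $M\ge10n$ and $T=\L_{M+3n}\setminus\L_{M-3n}$ we obtain
\begin{equation}\label{square}
R_T(\nabla\one_{\L_M})\ge\exp\big(-8M(\s_0+Cn^{-1}\log n)-Cn\big).
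\end{equation}

\subsection{Cuts}\label{sec:cuts}
Attach to the bonds independent variables $U_e\ge0$, independent of $\eta$, which exceed $t$ with probability $e^{-2\b t}$. Call $e=xy$ a \emph{$k$-cut} if the distance from $k$ to the interval with endpoints $\eta(x),\eta(y)$ is at most $U_e$. The point of the definition is the identity
\begin{equation}\label{cut}
e^{-\b|\eta(x)-\eta(y)|}\,\mathrm{Prob}(xy\text{ is a $k$-cut}\mid\eta)=e^{-\b|\eta(x)-k|}\,e^{-\b|\eta(y)-k|}.
\end{equation}
Let $\cC^k(S)$ consist of $S$ and the sites joined to $S$ by a path containing no $k$-cut. Under $\P_V$ we set
\[
\cA=V\setminus\cC^1(V^c).
\]
Note that $\eta\le0$ off $\cA$. If $V$ is hole-free, then so is every union of connected components of $\cA$.

\begin{lemma}\label{lem:markov}
\begin{enumerate}[(i)]
\item Under $\P_V$, condition on $V\setminus\cC^k(V^c)=A$ and on the heights off $A$. Then the heights in $A$ have law $\P_A^k$, and the $U_e$ of the bonds inside $A$ are still independent, with their original law.
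\item For $S\subset A\subset V$,
\[
\P_V(\cC^k(S)=A)=R_{V\setminus A}(k\nabla\one_A)\,\P_V(\cC^0(S)=A).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the event says that all bonds of $\partial_eA$ are $k$-cuts, and imposes a connectivity condition on one side of $\partial_eA$. By \eqref{cut} the two sides decouple, each seeing the boundary height $k$. This is (i). In (ii), the total weight of the heights in $A$ does not depend on $k$, by vertical translation, and that of the remaining heights is $Z_{V\setminus A}R_{V\setminus A}(k\nabla\one_A)$.
\end{proof}

Let $\omega$ be the set of bonds that are not $0$-cuts. The next lemma is known \cite{LO,Lam}, and its proof for SOS is short.

\begin{lemma}\label{lem:abs}
Under $\P_V$ the pair $(|\eta|,\omega)$ is positively associated and stochastically increasing in $V$. Given the pair, the signs of the clusters of $\omega$ on which $\eta\ne0$ are independent and fair.
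\end{lemma}

\begin{proof}
Write $\eta=sa$ with $a=|\eta|$ and signs $s$. Then $|\eta(x)-\eta(y)|=a_x\vee a_y-s_xs_y(a_x\wedge a_y)$. Given $a$, the signs form an Ising model with couplings $J_{xy}=\b(a_x\wedge a_y)$, and $\omega$ is its FK representation. The weight of $a$ is
\[
2^{-\#\{x\in V:\,a_x=0\}}\,Z_{\rm Ising}(J)\prod_{xy}e^{-\b(a_x\vee a_y)}.
\]
By the Griffiths inequalities $\log Z_{\rm Ising}$ is increasing and supermodular in $J$. Since $J(a\wedge a')=J(a)\wedge J(a')$ and $J(a\vee a')\ge J(a)\vee J(a')$, the weight satisfies the lattice condition. FK measures are positively associated and increasing in $J$, so the pair is positively associated. Reducing $V$ amounts to conditioning on a decreasing event.
\end{proof}

\begin{proposition}\label{pr:decay}
Suppose $\s_0>0$. Let $V$ be hole-free and let $\cA(x)$ be the connected component of $x$ in $\cA$.
\begin{enumerate}[(i)]
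\item Both $\P_V(\diam\cA(x)\ge n)$ and $\P_V(\diam\cC^0(x)\ge n)$ are at most $Ce^{-cn}$.
\item $\P_V(\eta(x)\ge h)\le Ce^{-4\b h}$, and $\P_V(\eta(x)\ge h,\,\eta(y)\ge h)\le Ce^{-5\b h}$ for $x\ne y$.
\end{enumerate}
\end{proposition}

Let $\s_0>0$. By Lemma \ref{lem:abs}, the bounds on $\cC^0(x)$ and on a single height extend to all finite $V$. The same lemma shows that $(|\eta|,\omega)$ converges as $V\uparrow\Z^2$, with finite clusters, so the limit $\P$ exists. For $h\ge1$, the quantity $e^{4\b h}\P_{\L_m}(\eta(0)\ge h)$ is bounded, increasing in $m$ by Lemma \ref{lem:abs}, and increasing in $h$ by \eqref{energy}. Therefore
\begin{equation}\label{spike}
\lim_{h,m\to\infty}e^{4\b h}\,\P_{\L_m}(\eta(0)\ge h)=\lim_{h\to\infty}e^{4\b h}\,\P(\eta(0)\ge h)=\frac{c_\b}{1-e^{-4\b}}\in(0,\infty),
\end{equation}
where the first limit holds however $h$ and $m$ diverge.

\subsection{The variational problem}
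Let $\s_0>0$. For a planar set $A$ let $\cW(A)$ be the $\s$-length of its boundary. By rotation invariance this is also the integral of $\s$ over the unit normal. Note that $4\l_+\l_-=4\s_0^2-|\sW|\ge0$. Define
\begin{equation}\label{phi}
\varphi(\l)=\begin{cases}4\l,&0\le\l\le\l_+,\\ 8\s_0-4\l_+\l_-/\l,&\l\ge\l_+.\end{cases}
\end{equation}
For $0\le r\le1/\s_0$ let $\sP_r=r\sW+(1-r\s_0)Q$. These convex subsets of $Q$ decrease with $r$. Since $\cW(\sW)=2|\sW|$ and $\cW(Q)=8\s_0$,
\begin{equation}\label{plaq}
|\sP_r|=4-4\l_+\l_-r^2,\qquad\cW(\sP_r)=8\s_0-8\l_+\l_-r.
\end{equation}
Thus $\cW(A)+\l|Q\setminus A|=\varphi(\l)$ for $A=\sP_{1/\l}$ if $\l\ge\l_+$, and for $A=\emptyset$ if $\l\le\l_+$. These choices are optimal, as in \cite{SS}.

\begin{lemma}\label{lem:var}
For $\l\ge0$ and every compactly supported Lipschitz function $u:\R^2\to[0,1]$,
\[
\int_{\R^2}\s(\nabla u)+\l\int_Q(1-u)\ge\varphi(\l).
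\]
\end{lemma}

\begin{proof}
By mollification, Sard's theorem and the coarea formula, it suffices to show $\cW(A)+\l|Q\setminus A|\ge\varphi(\l)$ for bounded smooth sets $A$. Replace each component of $A$ by the intersection of its closed convex hull with $Q$. If two of the resulting sets meet, replace them by the convex hull of their union. If they are all disjoint, slide two of them inside $Q$ until a first contact occurs. This is possible because a planar convex set contains the center of its bounding rectangle, and that center can be moved to the origin. These operations neither increase the total perimeter nor decrease the covered area of $Q$. So we may assume that $A\subset Q$ is convex.

We use Minkowski's inequality \cite{Sch}: for a convex body $\sP$ with support function $h_\sP$, the integral of $h_\sP$ over the normals of $A$ is at least $2\sqrt{|A||\sP|}$. Suppose first that $|A|=|\sP_r|$ with $0<r\le1/\s_0$. The $\ell^1$-perimeter of $A$ is at most $8$, so
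\[
r\cW(A)+8(1-r\s_0)\ge2|\sP_r|=r\cW(\sP_r)+8(1-r\s_0).
\]
Thus $\cW(A)\ge\cW(\sP_r)$. If instead $|A|\le|\sP_{1/\s_0}|$, use $\cW(A)\ge2\sqrt{|A||\sW|}$, which is an equality for $\emptyset$ and for $\sP_{1/\s_0}$, and concavity in $|A|$. In all cases $A$ does no better than $\emptyset$ or some $\sP_r$. Minimizing by means of \eqref{plaq} gives \eqref{phi}.
\end{proof}

Set
\[
\l_h=c_\b Le^{-4\b h},\qquad\Sigma_K(L)=\sum_{h>K}\varphi(\l_h).
\]
The largest $h$ with $\l_h\ge\l_+$ is $N=\lfloor\frac1{4\b}\log L+u_0\rfloor$. Summing the geometric series on either side of $N$, we find that for fixed $K\ge0$
\begin{equation}\label{Sigma}
\Sigma_K(L)=2\tau_\b(0)\log L+\Phi_\b\Big(\frac{\log L}{4\b}\Big)-8\s_0K+o(1).
\end{equation}
The expression \eqref{Phi} is not constant in $t$, and it has the same value at $t=0$ and $t=1$. When $\s_0=0$ we put $\Sigma_K=\Phi_\b=0$, so that \eqref{Sigma} still holds.

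\section{Lower bound}\label{sec:lower}

With zero boundary condition we first lower the wall to a depth $K$. The effect of doing so is computed in Section \ref{sec:boundary}.

\begin{proposition}\label{pr:lower}
For every $\b>0$ there are numbers $\e_K\to0$ such that, for all large $K$,
\[
\limsup_{L\to\infty}\Big[-\frac1L\log\P_{\L_L}(F_K)-\Sigma_K(L)\Big]\le\e_K.
\]
If $\s_0>0$, then also $\limsup_L[-\frac1L\log\P(F_0)-\Sigma_0(L)]\le0$.
\end{proposition}

\subsection{The cost of one layer}
For $S\subset S'\subset\R^2$ let $\pi(S,S')$ be the infimum of $\P_V(S\cap\Z^2\subset\cA)$ over all finite $V\supset S'\cap\Z^2$.

\begin{lemma}\label{lem:layer}
\begin{enumerate}[(i)]
\item For every $\b>0$, all large $w$ and all $M\ge0$,
\[
-\log\pi(\L_M,\L_{M+w})\le(M+w)(8\s_0+Cw^{-1/5}).
\]
\item If $\s_0>0$, $\d>0$ and $\sP$ is a convex body with the origin in its interior, then
\[
-\log\pi(L\sP,(1+\d)L\sP)\le(1+\d)\cW(\sP)L+o(L).
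\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof when $\s_0>0$]
Let $S\subset S''\subset V$, and let $\g$ be a closed dual path with winding number $1$ on $S''$ and $0$ off $V$. The event $S\subset\cA$ is the same as $\cC^1(S)\subset V$. For $A\subset S''$ we have $R_{V\setminus A}(\nabla\one_A)=R_{V\setminus A}(\a^\g)\ge R_{V\setminus S''}(\a^\g)$. So Lemma \ref{lem:markov}(ii) gives
\begin{equation}\label{onelayer}
\P_V(S\subset\cA)\ge\P_V(\cC^0(S)\subset S'')\,R_{V\setminus S''}(\a^\g).
\end{equation}
Suppose $S''$ contains the $w'$-neighborhood of $S$, with $w'$ large. The event $\cC^0(S)\subset S''$ holds if $\diam\cC^0(x)<w'$ for every site $x$ of $S$ adjacent to $S^c$. By Lemma \ref{lem:abs} and Proposition \ref{pr:decay}(i), its probability is at least $\exp(-C|\partial_eS|e^{-cw'})$.

For (i), take $S''=\L_{M+\lfloor w/4\rfloor}$ and use \eqref{square} for the square $\L_{M+\lfloor w/2\rfloor}$, with $n=\lfloor\sqrt w\rfloor$.

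For (ii), take $S''=\Z^2\cap(1+\d/4)L\sP$ and a convex polygon $\sP'$ between $(1+\d/3)\sP$ and $(1+2\d/3)\sP$. Let $\g$ follow the boundary of $L\sP'$. Once the sides are shortened by a constant at both ends, their $r$-neighborhoods are disjoint. Lemma \ref{lem:tension}(ii) and \eqref{loop} then bound the last factor in \eqref{onelayer} from below by $e^{-L\cW(\sP')-o(L)}$. Finally, $\cW(\sP')\le(1+\d)\cW(\sP)$.
\end{proof}

When $\s_0=0$ the first factor in \eqref{onelayer} is not under control. We use the following substitute.

\begin{lemma}\label{lem:rough}
If $\s_0=0$ and $w$ is large, there are $x,y\in\L_{4w}$ at distance at least $w$ such that $\P_{\L_{4w}}(y\in\cC^0(x))\ge\exp(-w^{4/5})$.
\end{lemma}

\begin{proof}
Let $V=\L_{4w}$. If $\P_V(\cC^0(\L_w)\subset\L_{2w})\le1/2$, a union bound gives the claim. Otherwise let $k=\lfloor w^{1/4}\rfloor$ and $n=\lfloor\sqrt w\rfloor$. Apply \eqref{square} to the squares $\L_{3w+10nj}$, $1\le j\le k$, whose annuli are disjoint. As in \eqref{onelayer},
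\[
\P_V(\cC^k(\L_w)\subset\L_{2w})\ge\tfrac12\exp(-Cw^{3/4}\log w).
\]
On this event $A=V\setminus\cC^k(V^c)$ contains $\L_w$. Condition on any such $A$. By Lemmas \ref{lem:markov}(i) and \ref{lem:ginibre}(ii), with probability at least $1/2$ all heights in $\L_w$ exceed $k/2$ and all $U_e$ in $\L_w$ are below $k/2$. Then $\L_w$ contains no $0$-cut, and we can take two of its corners as $x,y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:layer}(i) when $\s_0=0$]
Apply Lemma \ref{lem:rough} at scale $w'=\lfloor w/50\rfloor$ and put $z=y-x$. By symmetry we may assume $w'\le z_1=\|z\|_\infty\le8w'$. Let $z'$ be an image of $z$ under a lattice symmetry and suppose $x'+\L_{8w'}\subset V$. By Lemma \ref{lem:abs}, with $\P_V$-probability at least $\frac12\exp(-w^{4/5})$ a path of positive sites joins $x'$ to $x'+z'$ within $x'+\L_{8w'}$.

Two such increments add up to a displacement $2z_1$ along either axis. Choose a multiple $M'$ of $z_1$ in $[M+20w',M+28w']$. We can then follow the boundary of $[-M',M']^2$ with at most $C(M+w)/w$ increments, and all the boxes involved lie in $\L_{M+w}\setminus\L_M$. By FKG, with probability at least $\exp(-C(M+w)w^{-1/5})$ there is a closed path of positive sites winding around $\L_M$. Since $\cC^1(V^c)$ contains no positive site, this forces $\L_M\subset\cA$.
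\end{proof}

\begin{corollary}\label{cor:rough}
$\s_0>0$ if and only if $\b>\b_R$.
\end{corollary}

\begin{proof}
If $\s_0>0$, the variance is bounded by Proposition \ref{pr:decay}(ii). Conversely, Lammers \cite[Theorem 1]{Lam} proved that if the variance is bounded, then the covariance of $\operatorname{sgn}\eta(x)$ and $\operatorname{sgn}\eta(y)$ under $\P$ decays exponentially in $|x-y|$. By Lemma \ref{lem:abs} this covariance dominates $\P_V(y\in\cC^0(x))$ for $x\ne y$. Lemma \ref{lem:rough} then rules out $\s_0=0$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:lower}}
Let $S_K\supset S_{K+1}\supset\dots\supset S_n\supset S_{n+1}=\emptyset$ be finite sets with $S_K\supset\L_L$. We claim that
\begin{equation}\label{chain}
\P_{S_K}(F_K)\ge\prod_{h=K+1}^n\pi(S_h,S_{h-1})\ \prod_{h=K}^n\ \prod_{x\in\L_L\cap S_h\setminus S_{h+1}}\P_{S_K}(\eta(x)\ge-h).
\end{equation}
Let $p_h$ be the infimum of $\P_V(\eta\ge-h\text{ on }\L_L\cap S_h)$ over $S_h\subset V\subset S_K$. By FKG we may separate the sites of $S_h\setminus S_{h+1}$ from one another and from $S_{h+1}$. By Lemma \ref{lem:abs} each of them contributes at least $\P_{S_K}(\eta(x)\ge-h)$. By Lemma \ref{lem:markov}(i),
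\[
\P_V(\eta\ge-h\text{ on }\L_L\cap S_{h+1})\ge\pi(S_{h+1},S_h)\,p_{h+1}.
\]
Induction gives \eqref{chain}.

\smallskip\noindent\emph{The low layers.} Take $S_h=\L_{L-h^{11}+K^{11}}$, the empty set if the index is negative. For $K$ large, Lemma \ref{lem:layer}(i) gives
\[
-\log\pi(S_h,S_{h-1})\le L(8\s_0+Ch^{-2}).
\]
The set $S_h\setminus S_{h+1}$ has at most $CLh^{10}$ sites, all within distance $Ch^{11}$ of $\L_L^c$. By Lemma \ref{lem:ginibre}(ii) they cost at most $CLh^{10}\exp(-ch/\sqrt{\log h})$ in \eqref{chain}. Put
\[
\e_K=C\sum_{h\ge K}\big(h^{-2}+h^{10}e^{-ch/\sqrt{\log h}}\big).
\]
If $\s_0=0$ we use these squares until they become empty, and the proof is complete.

\smallskip\noindent\emph{The top layers.} Let $\s_0>0$, and fix $J\ge1$ and $\d>0$. It suffices to consider a subsequence along which $\l_N$ converges, say to $\l^*\ge\l_+$. Use the squares above for $h\le N-J$. For $0\le j<J$ take
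\[
S_{N-j}=\Z^2\cap(1+\d)^{j-J-1}L\,\sP_{r_j},\qquad r_j=e^{-4\b j}/\l^*,
\]
and take $S_h=\emptyset$ for $h>N$. For large $L$, Lemma \ref{lem:layer}(ii) gives
\[
-\log\pi(S_{N-j},S_{N-j-1})\le(1+\d)\cW(\sP_{r_j})L+o(L).
\]
For $h\ge N-J$, Lemma \ref{lem:abs} and \eqref{spike} give $-\log\P_{S_K}(\eta(x)\ge-h)\le(1+o(1))L^{-1}\sum_{i>h}\l_i$. So the sites of $S_{N-J}$ cost at most
\[
(1+o(1))\sum_{i>N-J}\frac{\l_i}L\,|\L_L\setminus S_i|.
\]
By the remark after \eqref{plaq}, these contributions add up to at most $L\sum_{h>N-J}\varphi(\l_h)+C_J\d L+o(L)$. Moreover $\sum_{h\le N-J}(8\s_0-\varphi(\l_h))\le Ce^{-4\b J}$. Letting $\d\to0$ and then $J\to\infty$ proves the first assertion.

\smallskip\noindent\emph{Infinite volume.} Take $K=0$ and $S_0=\L_M$ with $M$ arbitrarily large. Keep the same top layers, and use $S_h=\L_{L+(N-h)\lfloor\sqrt L\rfloor}$ for $1\le h\le N-J$. Each of these squares costs at most $8\s_0L+CL^{9/10}$, and no site of $\L_L$ lies outside $S_{N-J}$. The second assertion follows in the same way. \qed

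\section{An exchange inequality for the SOS model}\label{sec:exchange}

Fix a finite set $V$. A \emph{test} is a triple $(T,E,s)$ with $T\subset V$, $\cB_T\subset E\subset\cB_V$ and $s:\Z^2\to\{0,1\}$. Its form is $\a=\one_E\nabla s$. Its event $\cE$ is that there exists $\bar s:\Z^2\to\{0,1\}$, equal to $s$ off $T$, such that
\begin{equation}\label{test}
xy\in E,\ \bar s(x)=1,\ \bar s(y)=0\quad\Longrightarrow\quad xy\text{ is a $1$-cut and }\eta(y)\le0.
\end{equation}
Such a bond is automatically a $0$-cut too. Write
\[
Z_V^\xi[\a]=\sum_{\eta\in\Omega_V^\xi}\exp\Big(-\b\sum_{e\in\cB_V}|\nabla\eta(e)-\a(e)|\Big).
\]

\begin{theorem}\label{th:exchange}
Let $\b>0$ and let $(T_i,E_i,s_i)$ be tests with pairwise disjoint sets $E_i$, forms $\a_i$ and events $\cE_i$. For every boundary condition $\xi$,
\[
Z_V^\xi\,\P_V^\xi\Big(\bigcap_i\cE_i\Big)\le Z_V^\xi\Big[\sum_i\a_i\Big]\prod_iR_{T_i}(\a_i)\le Z_V\prod_iR_{T_i}(\a_i).
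\]
\end{theorem}

\begin{proof}
The second inequality is the bound $R_V\le1$. For the first, fix the heights $\zeta$ off $\bigcup T_i$. Both sides then factorize, so it suffices to consider one test. Let $\cZ(\zeta)=\sum_{\eta\in\Omega_T^\zeta}\exp(-\b\sum_{e\in E}|\nabla\eta(e)|)$. We must show
\begin{equation}\label{exch}
\cZ(\zeta)\,\P_T^\zeta(\cE)\le R_T(\a)\,\cZ(\zeta-s).
\end{equation}

Work on the graph with bond set $E$, and let $X$ be its vertex set. For $j=0,1$ let $X^j=\{x\in X\setminus T:s(x)=j\}$. Let $Y^j$ consist of $X^j$ and the vertices joined to it by a path in $E$ with no $j$-cut. On $\cE$ we have $\bar s=j$ on $Y^j$. Hence $Y^0$ and $Y^1$ are disjoint, $T'=X\setminus(Y^0\cup Y^1)$ is contained in $T$, and \eqref{test} applies to every bond between $Y^1$ and $Y^0$.

Fix such a pair $(Y^0,Y^1)$. A bond $xy$ from $Y^j$ to $T'$ is a $j$-cut, so it has weight $e^{-\b|\eta(x)-j|}e^{-\b|\eta(y)-j|}$. A bond with $x\in Y^1$ and $y\in Y^0$ is a $1$-cut with $\eta(y)\le0$, so it has weight
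\[
e^{-\b|\eta(x)-1|}\;e^{-\b}\;e^{-\b|\eta(y)|}.
\]
Now drop the constraints $\eta(y)\le0$. The pair contributes to the left side of \eqref{exch} at most
\[
W^0\,W^1\,Z_{T'}\,R_{T'}(\one_E\nabla\one_{Y^1}).
\]
Here $W^j$ is the total weight of the configurations on $Y^j$ that equal $\zeta$ on $X^j$ and in which every vertex is joined to $X^j$ inside $Y^j$ without using a $j$-cut. It includes a factor $e^{-\b|\eta(x)-j|}$ for each bond of $E$ leaving $Y^j$ at $x$. By Lemma \ref{lem:ginibre}(i) and \eqref{gauge},
\[
R_{T'}(\one_E\nabla\one_{Y^1})\le R_T(\one_E\nabla\one_{Y^1})=R_T(\a).
\]

Finally, lower all heights in $Y^1$ by one. By \eqref{cut}, $W^0W^1Z_{T'}$ is exactly the contribution to $\cZ(\zeta-s)$ of the event that the sets reached from $X^0$ and from $X^1$ without using a $0$-cut are $Y^0$ and $Y^1$. These events are disjoint for distinct pairs, and \eqref{exch} follows.
\end{proof}

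\subsection{Steps}
A \emph{step} is a simple oriented dual path whose bonds are $1$-cuts, belong to $\cB_V$, and have a site of height at most $0$ on their right. Let $B$ be a rectangle of sites and let $a\ne b$ be dual sites on the boundary of $\bar B$. We write $\cE(B,a,b)$ for the event that a step joins $a$ to $b$ within $\bar B$.

\begin{corollary}\label{cor:bk}
If $V$ is hole-free and the rectangles $\bar B_i$ are pairwise disjoint, then
\[
Z_V^\xi\,\P_V^\xi\Big(\bigcap_i\cE(B_i,a_i,b_i)\Big)\le Z_V\prod_iG_{\bar B_i}(a_i,b_i).
\]
\end{corollary}

\begin{proof}
Drop the index $i$. Let $\g$ be a simple path in $\bar B$ from $a$ to $b$ that uses only bonds of $\cB_V$; if there is none, the event is empty. Let $s_\g$ be the indicator of the sites of $B\cup\partial B$ to the left of $\g$, so that $\nabla s_\g=\a^\g$ on $\cB_B$. The values of $s_\g$ on $\partial B$ depend only on $a$ and $b$. So do its values on $B\setminus V$, since each site there is joined to $\partial B$ within $V^c$. Hence $\cE(B,a,b)$ implies the event of the test $(B\cap V,\cB_B\cap\cB_V,s_\g)$. The form of this test is $\a^\g$, and $R_{B\cap V}(\a^\g)\le G_{\bar B}(a,b)$.
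\end{proof}

For a rectangle $B$, let $2k_B(\xi)$ be the total variation of $\xi$ along $\partial B$, taken in cyclic order. Let $\mathbf d_B(\xi)\in\Z^2$ have as first coordinate the sum of $\xi$ over the right side of $\partial B$ minus its sum over the left side. Define the second coordinate likewise from the top and bottom sides.

\begin{corollary}\label{cor:gauss}
$Z_B^\xi\le k_B(\xi)!\;e^{-\s(\mathbf d_B(\xi))}Z_B$.
\end{corollary}

\begin{proof}
We use induction on $k=k_B(\xi)$, the case $k=0$ being trivial. After adding a constant, $\xi$ takes values both $\le0$ and $\ge1$. Orient the bonds of $\cB_B$ separating $\{\eta\ge1\}$ from $\{\eta\le0\}$ so that the former set is on the left. They form a flow whose sources and sinks are the points where $\one\{\xi\ge1\}$ changes value along the boundary. There are at most $k$ sinks.

Fix a source $a$. In every configuration a step joins $a$ to some sink $b$. Let $s_{ab}$ be the boundary value of $s_\g$ from the previous proof. Theorem \ref{th:exchange} with $V=T=B$ gives
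\[
Z_B^\xi\le\sum_bG_{\bar B}(a,b)\,Z_B^{\xi-s_{ab}}.
\]
Now $k_B(\xi-s_{ab})=k-1$, and $\mathbf d_B(s_{ab})$ is $b-a$ rotated by a right angle. We conclude by Lemma \ref{lem:tension}(i) and the triangle inequality for $\s$.
\end{proof}

We shall use the following remark. A dual path of diameter at least $n$ has a subpath joining opposite sides of some dual square of side $n$, within that square, and the square can be chosen to contain the starting point of the path. To see this, stop the path when its bounding rectangle first has a side of length $n$.

\subsection{Proof of Proposition \ref{pr:size}}
Let $g_n$ be the maximum of $G_{\bar B}(a,b)$ over $a,b$ on opposite sides of a square $\bar B$ of side $n$. Put $t_n=-n^{-1}\log g_n\le\b$. By Lemma \ref{lem:tension}, $t_n\to\s_0$.

Let $n'=n(n+1)$. Take a square $B$ of side $n'$, with $a$ on its left side and $b$ on its right side attaining $g_{n'}$. Then $g_{n'}=Z_B^{s_{ab}}/Z_B$. Under $\P_B^{s_{ab}}$ there is always a step from $a$ to $b$. It traverses $n$ fixed disjoint vertical slabs of width $n$, and inside each slab it crosses a square of side $n$. There are at most $Cn^4$ choices per slab for the square and the two endpoints. Corollary \ref{cor:bk} therefore gives $g_{n'}\le(Cn^4g_n)^n$, so that
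\[
t_{n(n+1)}\ge t_n-Cn^{-1}\log n.
\]
Iterating the map $n\mapsto n(n+1)$ and summing the errors, we get $t_n\le\s_0+Cn^{-1}\log n$.

By reflection and \eqref{supermult}, a displacement $2n$ along $[a,b]$ has weight at least $g_n^2$ in $\sD$. The final stretch, of length less than $2n$, is handled by \eqref{dual}. \qed

\subsection{Proof of Proposition \ref{pr:decay}}
(i) The set $\cA(x)$ is connected and hole-free. Its boundary is therefore a simple dual circuit, and its counterclockwise arcs are steps. If $\diam\cA(x)=n$, a step crosses a square of side $n$ within distance $Cn$ of $x$. By Corollary \ref{cor:bk} this has probability at most $Cn^4e^{-\s_0n}$. A nontrivial cluster $\cC^0(x)$ is positive with probability $1/2$, and it is then contained in $\cA(x)$. This proves (i).

(ii) First let $V$ be a fixed finite set. A configuration is determined by the numbers $n_A^\pm$ of times that each nonempty $A\subset V$ occurs among the level sets $\{\pm\eta\ge k\}$, $k\ge1$. Its energy is $\sum_A(n_A^++n_A^-)|\partial_eA|$. We have $|\partial_eA|=4$ for singletons and $|\partial_eA|\ge6$ otherwise. The event $\eta(x)\ge h$ means $\sum_{A\ni x}n_A^+\ge h$, and the two-site event means $\sum_{A\ni x,y}n_A^+\ge h$. Summing freely over the $n_A^\pm$ and using $Z_V\ge1$ gives both bounds, with a constant depending on $V$.

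Let $q_1(h)$ and $q_2(h)$ be the suprema of the two probabilities over all hole-free $V$ and all sites. By (i) there is $r$ such that $\P_V(\diam\cA(x)>r)\le\d:=\frac12e^{-5\b}$ for all such $V$. Condition on $\cA$. By Lemma \ref{lem:markov}(i) its components carry independent SOS surfaces with boundary height $1$. Those of diameter at most $r$ have finitely many shapes. Hence, for $h\ge1$,
\[
q_1(h)\le\d\,q_1(h-1)+Ce^{-4\b h},\qquad q_2(h)\le\d\,q_2(h-1)+q_1(h-1)^2+Ce^{-5\b h}.
\]
These recursions imply (ii). \qed

\section{Upper bound}

Throughout this section $\s_0>0$ and $L$ is large.

\begin{proposition}\label{pr:upper}
For every fixed $K\ge0$, uniformly in $M\ge L$,
\[
\log\P_{\L_M}(F_K)\le-L\,\Sigma_K(L)+o(L).
\]
\end{proposition}

Tile $\Z^2$ by square \emph{blocks} of side $\ell=\lfloor L^{1/20}\rfloor$, and let $m=\lfloor\sqrt\ell\rfloor$. For $V\subset\Z^2$, let $v(V)$ be $\ell^2$ times the number of blocks that are contained in $\L_L$ but not in $V$. Fix $\e\in(0,1/2)$ and put
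\[
\d_h=L^{-1}\min\{(1-\e)\l_h,\ \log^2L\},\qquad\rho_h=\sum_{j>h}\d_j\le CL^{-1}\log^3L.
\]
We remove one layer at a time, keeping track of
\[
\Xi_h=\sup_{V\text{ hole-free}}e^{-\rho_hv(V)}\,\P_V(F_h)\le1.
\]

\begin{lemma}\label{lem:rec}
Uniformly in $h\ge1$,
\[
\Xi_{h-1}\le\Xi_h\exp\big(-L\varphi(L\d_h)+CL^{0.99}\log L\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pr:upper}]
Since $v(\L_M)=0$, we have $\P_{\L_M}(F_K)\le\Xi_K$. Iterate Lemma \ref{lem:rec} for $K<h\le\b^{-1}\log L$. By \eqref{phi},
\[
\varphi(\l)-\varphi((1-\e)\l)\le C\e\min(\l,1/\l),\qquad 8\s_0-\varphi(\log^2L)\le C/\log^2L.
\]
So the sum of $\varphi(L\d_h)$ over this range is at least $\Sigma_K(L)-C\e-o(1)$. Now let $\e\to0$.
\end{proof}

The proof of Lemma \ref{lem:rec} rests on a surface estimate and a bulk estimate.

\subsection{The surface term}

\begin{lemma}\label{lem:grid}
Let $S,T$ be disjoint finite sets with $|T|+|\partial_eS|\le L^{1.1}$, and let $0\le\d\le L^{-1}\log^2L$. Then
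\[
R_T(\nabla\one_S)\,e^{-\d|\L_L\setminus S|}\le\exp\big(-L\varphi(L\d)+L^{0.7}\big).
\]
\end{lemma}

\begin{proof}
For any finite $T$ disjoint from $S$ and any $x\in T$, since $Z_{T\setminus\{x\}}\le Z_T$,
\begin{equation}\label{pin}
R_{T\setminus\{x\}}(\nabla\one_S)\ge R_T(\nabla\one_S)\,\P_T^{\one_S}(\eta(x)=0)\ge c\,R_T(\nabla\one_S).
\end{equation}
Indeed, $\P_T^{\one_S}$ lies stochastically between $\P_T^0$ and $\P_T^1$. So $\eta(x)$ is uniformly tight by Proposition \ref{pr:decay}(ii), and \eqref{energy} applies.

Let $n=\lfloor\sqrt L\rfloor$. For $z\in\{0,\dots,n-1\}^2$ let $\Gamma_z$ be the grid of sites $x$ with $x_1\equiv z_1$ or $x_2\equiv z_2$ modulo $n$. Its complement consists of square cells $B$ of side $n-1$, with disjoint bond sets $\cB_B$. Remove $T\cap\Gamma_z$ from $T$ by \eqref{pin}, and discard the factors coming from bonds inside the grid, which are at most one. The rest factorizes over the cells. Enlarge $T\cap B$ to $B$ by Lemma \ref{lem:ginibre}(i), and apply Corollary \ref{cor:gauss}. This gives
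\begin{equation}\label{cells}
\log R_T(\nabla\one_S)\le C|T\cap\Gamma_z|+\sum_B\Big(Ck_B(\one_S)\log n-\s(\mathbf d_B(\one_S))\Big).
\end{equation}

For $y\in\R^2$ let $u(y)=n^{-2}|\bar S\cap(y+[0,n]^2)|$ and $B(y)=\lfloor y\rfloor+\{1,\dots,n-1\}^2$. Let $b(y)$ be the number of bonds of $\partial_eS$ within distance $3$ of the boundary of $y+[0,n]^2$. The coordinates of $n^2\nabla u(y)$ are the differences of the lengths of $\bar S$ on opposite sides of that square. Hence, for almost every $y$,
\[
|n^2\nabla u(y)-\mathbf d_{B(y)}(\one_S)|+k_{B(y)}(\one_S)\le Cb(y).
\]
Also $\int b(y)\,dy\le Cn|\partial_eS|$. Averaging \eqref{cells} over $z$ therefore yields
\[
\log R_T(\nabla\one_S)\le-\int\s(\nabla u)+C\big(|T|+|\partial_eS|\big)\frac{\log n}n.
\]
Finally $\int_{LQ}(1-u)\le|\L_L\setminus S|+CnL$, while Lemma \ref{lem:var}, rescaled by $L$, gives
\[
\int\s(\nabla u)+\d\int_{LQ}(1-u)\ge L\varphi(L\d).\qedhere
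\]
\end{proof}

\subsection{The bulk term}
For a block $B$, let $B^\circ$ be the set of its sites not adjacent to $B^c$. Let $F_h(B)$ be the event that $\eta\ge-h$ on $B$ and that no path of positive sites in $B$ has diameter at least $m$.

\begin{lemma}\label{lem:bulk}
For all $h\ge0$ and all boundary conditions $\zeta$, $\ \P_{B^\circ}^\zeta(F_h(B))\le e^{-\ell^2\rho_h}$.
\end{lemma}

\begin{proof}
Let $X$ be the union of $(B^\circ)^c$ and the clusters of positive sites of $B^\circ$ adjacent to it. The set $V'=\Z^2\setminus(X\cup\partial X)$ is hole-free. Given $X$ and the heights off $V'$, the surface in $V'$ is an SOS surface with nonpositive boundary condition. Let $B'$ be the set of sites at distance more than $3m$ from $B^c$. On $F_h(B)$ we have $V'\supset B'+\L_m$. By monotonicity in the boundary condition, it suffices to bound $\P_{V'}(\eta\ge-h\text{ on }B')$ for such $V'$.

Let $k$ be the least integer with $k>h$ and $e^{-4\b k}\le L^{-1/2}$. Use the Bonferroni inequality, Lemma \ref{lem:abs}, Proposition \ref{pr:decay}(ii) and \eqref{spike}. Since $\ell^2e^{-\b k}\le L^{-1/40}$, we get, uniformly in $h$,
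\begin{align*}
\P_{V'}\big(\min_{B'}\eta\le-k\big)&\ge|B'|\,\P_{\L_m}(\eta(0)\ge k)-C\ell^4e^{-5\b k}\\
&\ge(1-o(1))\,\ell^2\,\frac{c_\b e^{-4\b k}}{1-e^{-4\b}}.
\end{align*}
This exceeds $\ell^2\rho_h$. If $k=h+1$, that is due to the factor $1-\e$ in $\d_j$. Otherwise $e^{-4\b k}\ge cL^{-1/2}\gg\rho_h$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rec}}
Fix a hole-free $V$. Let $\cA^*$ be the union of the components of $\cA$ that meet $\L_L$ and have diameter at least $m$. It is hole-free. Let $F=\{\eta>-h\text{ on }\L_L\setminus\cA^*\}$. By Lemma \ref{lem:markov}(i),
\begin{equation}\label{peel}
\P_V(F_{h-1})=\E_V\big[\one_F\,\P_{\cA^*}(F_h)\big]\le\Xi_h\,\E_V\big[\one_F\,e^{\rho_hv(\cA^*)}\big].
\end{equation}
Let $\cT$ be the set of blocks containing an endpoint of a bond of $\partial_e\cA^*$, and let $T$ be the intersection of their union with $V$. Let $S$ be the union of the other blocks that are contained in $\cA^*$. Then $S\subset\cA^*\subset S\cup T$ and $v(\cA^*)\le v(S)$. Put $n_0=L^{0.99}$, and call $(\cT,S)$ \emph{good} if $|\cT|\le n_0$ and all blocks of $\cT$ lie in $\L_{2L^2}$.

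\smallskip\noindent\emph{Bad pairs.} By Proposition \ref{pr:decay}(i), $\cA^*\subset\L_{L^2}$ except with probability $e^{-cL^2}$. Within distance $m+1$ of each block of $\cT$ there is a square of side $m$ crossed by a step. If $|\cT|>n_0$, at least $n_0/9$ blocks of $\cT$ are congruent modulo $3\ell$, and their squares are disjoint. By Corollary \ref{cor:bk}, the pair is bad with probability at most
\[
e^{-cL^2}+\big(CL^4m^2e^{-\s_0m}\big)^{n_0/9}\le e^{-L^{1.01}}.
\]
Since $\rho_hv(\cA^*)\le CL\log^3L$, bad pairs contribute at most $e^{-L^{1.005}}$ to the last expectation in \eqref{peel}.

\smallskip\noindent\emph{Good pairs.} In the lattice of blocks, $S$ is a union of finite components of the complement of $\cT$, and there are at most $4n_0$ of these. So there are at most $\exp(Cn_0\log L)$ good pairs. Each of them satisfies $|T|\le\ell^2n_0$ and $|\partial_eS|\le4\ell n_0$, so Lemma \ref{lem:grid} applies to it.

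Fix a good pair. Call a block \emph{outer} if it is contained in $\L_L\cap V$, is not in $\cT$, and is disjoint from $S$. The total volume of the outer blocks is at least $v(S)-v(V)-\ell^2n_0$.

Suppose that this pair occurs, together with $F$. Then the event $\cE$ of the test $(T,\cB_V,\one_S)$ holds, with $\bar s=\one_{\cA^*}$. Also $F_{h-1}(B)$ holds for each outer block $B$, because $B$ is disjoint from $\cA^*$ and every positive site belongs to $\cA$. The event $\cE$ does not depend on the heights in the sets $B^\circ$ of outer blocks. Condition on everything else, and apply Lemma \ref{lem:bulk} and then Theorem \ref{th:exchange}. The probability that the pair and $F$ both occur is at most
\[
R_T(\nabla\one_S)\exp\big(-\rho_{h-1}(v(S)-v(V)-\ell^2n_0)\big).
\]
Multiply by $e^{\rho_hv(S)-\rho_{h-1}v(V)}$, and use $\rho_{h-1}-\rho_h=\d_h$ and $v(S)\ge|\L_L\setminus S|-C\ell L$. By Lemma \ref{lem:grid} the product is at most
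\[
R_T(\nabla\one_S)\,e^{-\d_h|\L_L\setminus S|+L^{0.1}}\le\exp\big(-L\varphi(L\d_h)+2L^{0.7}\big).
\]
Sum over the good pairs. Since $\varphi\le8\s_0$, the contribution of the bad pairs is negligible in comparison. The lemma now follows from \eqref{peel}. \qed

\section{The boundary term}\label{sec:boundary}

In this section $\b>0$ is arbitrary. A superscript $+$ indicates a floor at height zero. For an integer $K\ge0$ put
\[
\Delta_K(L)=\log\frac{\P_{\L_L}(F_K)}{\P_{\L_L}(F_0)}=\log\frac{Z_{\L_L}^{+,K}}{Z_{\L_L}^{+,0}}\in\big[0,\,\b K|\partial\L_L|\big].
\]

\begin{lemma}\label{lem:bdry}
For every $K$ the limit $b_K=\lim_{L\to\infty}\Delta_K(L)/L$ exists.
\end{lemma}

\begin{proof}
Constants may depend on $K$. We first show that
\begin{equation}\label{lift}
\P_{\L_L}^+(\eta(x)\ge K)\ge\exp\big(-C/d(x,\L_L^c)\big).
\end{equation}
Let $n(\eta)$ be the number of zeros in $\L_r$ of a nonnegative configuration. Lowering any subset of these zeros to $-1$ costs at most $4\b$ per site, and the original configuration can be recovered. Therefore
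\[
\E_{\L_r}^+\big[(1+e^{-4\b})^{n(\eta)}\big]\le e^{\Delta_1(r)}\le e^{Cr}.
\]
By Jensen's inequality, some $y\in\L_r$ has $\P_{\L_r}^+(\eta(y)=0)\le C/r$. By \eqref{energy}, also $\P_{\L_r}^+(\eta(y)<K)\le C/r$. The measure $\P_V^+$ increases with $V$ by FKG. Translating $y$ to $x$, with $2r<d(x,\L_L^c)$, gives \eqref{lift} when the distance is large. For bounded distances \eqref{lift} follows from \eqref{energy}.

Fix $r\ge2$. Let $e^{\Gamma(r)}$ be the ratio between $Z_{\L_r}^{+,K}$ and the partition function in which one of the four sides is lowered to $0$. Raising the sides one at a time and using \eqref{supermod}, we get $\Delta_K(r)\le4\Gamma(r)$.

Inside $\L_L$, line the four sides with $k=4L/(r+1)+O(1)$ translates $B_i$ of $\L_r$. Each has exactly one side on the boundary of $\L_L$, no two are adjacent, and consecutive ones along a side are separated by a single line of sites. Let $X=\L_L\cap\bigcup_i\partial B_i$. By FKG and \eqref{lift},
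\[
\P_{\L_L}^+(\eta\ge K\text{ on }X)\ge e^{-Ck\log r}.
\]
Let $\xi$ equal $K$ on $\partial\L_L\cap\bigcup_i\partial B_i$, and $0$ on the remaining $O(k+r)$ boundary sites. Then $Z_{\L_L}^{+,K}\ge e^{-C(k+r)}Z_{\L_L}^{+,\xi}$.

The ratio $Z_{\L_L}^{+,\xi}/Z_{\L_L}^{+,0}$ is the $\P_{\L_L}^+$-mean of a product of $k$ factors. The $i$-th factor is the ratio of the partition functions in $B_i$ with outer side at $K$ and at $0$, given the heights on $X$. By \eqref{supermod} it is at least $e^{\Gamma(r)}$ when $\eta\ge K$ on $X$. Hence
\[
\Delta_K(L)\ge k\big(\Gamma(r)-C\log r\big)-Cr,\qquad\text{so}\qquad\liminf_{L\to\infty}\frac{\Delta_K(L)}L\ge\frac{\Delta_K(r)-C\log r}{r+1}.
\]
Taking the upper limit in $r$ concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
The dichotomy at $\b_R$ is Corollary \ref{cor:rough}. Equation \eqref{main2} follows from Propositions \ref{pr:lower} and \ref{pr:upper} and from \eqref{Sigma}.

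For \eqref{main1}, consider $\kappa(L)=-L^{-1}\log\P_{\L_L}(F_0)-\Sigma_0(L)$. By Lemma \ref{lem:bdry} and \eqref{Sigma},
\[
\kappa(L)=\Big[-\frac1L\log\P_{\L_L}(F_K)-\Sigma_K(L)\Big]+b_K-8\s_0K+o(1).
\]
For large $K$, all limit points of the bracket lie in $[0,\e_K]$. This follows from Propositions \ref{pr:lower} and \ref{pr:upper}, the lower endpoint being trivial when $\s_0=0$. Since $\e_K\to0$, the sequence $\kappa(L)$ converges to the finite limit
\begin{equation}\label{kappa}
\kappa_\b=\lim_{K\to\infty}(b_K-8\s_0K).
\end{equation}

It remains to show that $\kappa_\b>0$. For $h\ge1$ and $t\in[0,1]$, let $\mu_{h,t}$ be the SOS measure in $\L_L$ with floor at $1-h$ and constant real boundary height $t$. Its partition function is $Z_{\L_L}\P_{\L_L}(F_{h-1})$ at $t=0$ and $Z_{\L_L}\P_{\L_L}(F_h)$ at $t=1$. Differentiating in $t$ gives
\[
n_h:=8\b-(b_h-b_{h-1})=\lim_{L\to\infty}\frac{2\b}L\int_0^1\sum_x\mu_{h,t}(\eta(x)\le0)\,dt,
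\]
where the sum runs over the inner endpoints of the bonds of $\partial_e\L_L$.

Put $p=\mu_{h+1,t}(\eta(x)\le0)$ and $q=\mu_{h+1,t}(\eta(x)=-h)$. By \eqref{energy} there is $a_h\in(0,1)$, depending only on $h$ and $\b$, such that $q\ge a_hp$ and $1-p\ge a_h$. Since $\mu_{h,t}$ is $\mu_{h+1,t}$ conditioned on $\{\eta>-h\}$, FKG gives
\[
\mu_{h,t}(\eta(x)\le0)\le\mu_{h+1,t}\big(\eta(x)\le0\bigm|\eta(x)>-h\big)=\frac{p-q}{1-q}\le(1-a_h^2)\,p.
\]
Thus $0\le n_h\le(1-a_h^2)\,n_{h+1}$. By \eqref{kappa},
\[
\kappa_\b=\sum_{h\ge1}\big(8(\b-\s_0)-n_h\big),
\]
and the series converges. So $n_h$ increases to $8(\b-\s_0)$, which is positive by Lemma \ref{lem:tension}(iii). All terms of the series are therefore nonnegative, and the first is at least $8a_1^2(\b-\s_0)>0$. \qed

\end{document}
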